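\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
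\newcommand{\bt}{\boxtimes}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Quasimodularity of $1$-point functions]{Quasimodularity of $1$-point functions for strongly finite vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that all $1$-point functions of a simple, self-dual, $C_2$-cofinite VOA of CFT type, rational or not, are sums of quasimodular forms on an explicit principal congruence subgroup. The proof compares $\ZZ_p$-twisted traces for large primes $p$. It needs the rigidity of the module category, conjectured by Huang, which we also prove.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A vertex operator algebra (VOA) is called \emph{strongly finite} if it is simple, self-dual, of CFT type and $C_2$-cofinite \cite{CG}. The rational ones are the strongly regular VOAs, for example the lattice theories $V_L$ and their fixed points $V_L^+$. The others, such as the triplet algebras and the even part of the symplectic fermions, are chiral algebras of logarithmic conformal field theory. In this paper we determine what kind of modular objects the $1$-point functions of a strongly finite VOA are.

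\medskip
If $V$ has central charge $c$ and $M$ is a $V$-module, these functions are
\[
Z_M(v,\tau):=\Tr_M o(v)q^{L(0)-c/24}\qquad (v\in V,\ q=e^{2\pi i\tau}).
\]
The first of three problems that Mason and Mertens \cite{MM} formulate about them is to decide whether they are linear combinations of elliptic modular forms. They ask in particular which VOAs have all their $1$-point functions modular on a congruence subgroup. Their formulas for the symmetrized Heisenberg algebra of rank $n$ display two ways in which modularity can fail. The Eisenstein series $E_2$ appears, and different weights are mixed, as they already are in the character
\begin{equation}\label{eqsym}
\frac12\left(\frac1{\eta(\tau)^n}+\frac{\eta(\tau)^n}{\eta(2\tau)^n}\right).
\end{equation}
That VOA is not $C_2$-cofinite. But for $n=-2d$ the same expression is the character of the even part of $d$ pairs of symplectic fermions, which is strongly finite \cite{Ab}. Our main result says that for a strongly finite VOA nothing worse ever happens.

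\medskip
To state it, fix an integer $N\geq2$ such that $N(h-c/24)\in\ZZ$ for the conformal weight $h$ of every simple $V$-module, and let $h_0$ be the least of these weights. Let $r$ be the largest size of a Jordan block of $L(0)$ on a $V$-module. We write $V_{[k]}$ for the states of weight $k$ in Zhu's square bracket grading.

\begin{thm}\label{thmmain}
Let $V$ be strongly finite, let $M$ be a $V$-module and let $v\in V_{[k]}$. Then
\[
Z_M(v,\tau)=\sum_{j=0}^{r-1}\ \sum_{i=0}^{j}f_{j,i}(\tau)E_2(\tau)^i,
\]
where $f_{j,i}$ is a modular form of weight $k+j-2i$ on the principal congruence subgroup $\Gamma(N)$, holomorphic in the upper half-plane and $O(|q|^{h_0-c/24})$ at every cusp.
\end{thm}

The inner sum is a quasimodular form of weight $k+j$. The bound on $j$ is sharp: for symplectic fermions $r=d+1$, and (\ref{eqsym}) has a term of weight $d$. Behind Theorem \ref{thmmain} is the following statement about the modular group.

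\begin{thm}\label{thmrep}
Let $V$ be strongly finite, and let $\cW$ be the representation of $\SL_2(\ZZ)$ generated by the maps $(v,\tau)\mapsto Z_M(v,\tau)$ for all $V$-modules $M$. Then
\[
\cW\cong\bigoplus_{j=0}^{r-1}\Sym^j(\CC^2)\otimes\rho_j,
\]
where each $\rho_j$ is a (possibly zero) representation of the finite group $\SL_2(\ZZ/N\ZZ)$.
\end{thm}

For rational $V$ we have $r=1$, and these theorems reduce to the \emph{congruence property}. It was established by Dong, Lin and Ng \cite{DLN}, building on work of Zhu \cite{Z}, Huang \cite{H1}, Bantay \cite{Ba} and Ng--Schauenburg \cite{NS}. For characters it also follows from the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}. All of these arguments need $\tau\mapsto\tau+1$ to act with finite order.

Much less was known without rationality. Miyamoto \cite{Mi1} proved that $\cW$ lies in a finite-dimensional space of pseudo-trace functions, and by \cite{WY} the ordinary traces alone do not span a representation unless $V$ is rational. Miyamoto's theorem does not say which representations occur, so a priori the $1$-point functions could be solutions of any modular differential equation with rational exponents. The shape predicted by Theorem \ref{thmrep} has been observed by explicit calculation for the triplet algebras and symplectic fermions \cite{Fl,FGST,Ab}; see \cite{CG} for a survey, and \cite{CKWZ} for a related congruence question about Hopf algebras. We know of no earlier general result.

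\medskip
Our proof applies a formula of McRae \cite{Mc2} to auxiliary VOAs, and that formula needs their module categories to be rigid. Huang proved rigidity for strongly regular VOAs \cite{H1} and conjectured it for all strongly finite ones \cite{H3}. It has been checked in families of examples such as \cite{TW}, and McRae \cite{Mc2} proved it when the $S$-transform of the vacuum trace is a combination of ordinary traces. We need it in general.

\begin{thm}\label{thmrigid}
The category of modules of a strongly finite VOA is rigid.
\end{thm}

By \cite[Main Theorem 1]{Mc2} it is then a factorizable finite ribbon category. The proof of Theorem \ref{thmrigid} adapts an idea of Etingof and Penneys \cite{EP}, who showed in a semisimple setting that a non-rigid object forces factorial growth of Hom spaces. We have not seen the non-semisimple version in print.

\medskip
We now outline the rest of the argument. Following Bantay \cite{Ba}, we consider the fixed points of a cyclic permutation of $V^{\otimes p}$, where $p$ is prime. The $S$-transforms of its twisted traces involve the transforms of $Z_M$ by matrices $\mat abpd$. McRae's formula shows that certain products of these transforms have coordinates in $\ZZ[e^{2\pi i/p}]$, and that changing $a$ amounts to Galois conjugation. For large $p$ these coordinates are forced to be rational, so the dependence on $a$ disappears. Dirichlet's theorem then shows that the transform of $Z_M$ by an element of $\Gamma(N)$ is a \emph{polynomial} in its bottom row, and both theorems follow from this.

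\medskip
Section \ref{S2} collects notation and background. Theorem \ref{thmrigid} is proved in Section \ref{Srigid}, which can be read on its own. Section \ref{Sstandard} recalls the theorems of Miyamoto and McRae, and Section \ref{Stwisted} works out their $\ZZ_p$-twisted consequences. The modular transforms are calculated in Section \ref{Scalc}, where we prove Theorems \ref{thmmain} and \ref{thmrep}.

\section{Notation and Background}\label{S2}

\subsection{Modular forms}
Let $\HH$ be the upper half-plane and put $\Gamma:=\SL_2(\ZZ)$. As $c$ is the central charge, we write a typical element of $\Gamma$ as $\gamma=\mat abmd$. We set
\[
S=\mat0{-1}10,\qquad T=\mat1101,\qquad L=\mat1011=S^{-1}T^{-1}S.
\]
As in \cite{MM} we normalize $E_2(\tau)=-\frac1{12}+2\sum_{n\geq1}\sigma_1(n)q^n$, so that
\begin{equation}\label{eqE2}
E_2(\gamma\tau)=(m\tau+d)^2E_2(\tau)-\frac{m(m\tau+d)}{2\pi i}.
\end{equation}

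\subsection{General definitions for VOAs and their modules}\label{SSVOA}
Throughout, $V$ is strongly finite. We assume $V\neq\CC\one$, the excluded case being trivial. A \emph{module} is a grading-restricted generalized module $M=\bigoplus_hM_h$, where $M_h$ is the generalized $h$-eigenspace of $L(0)$.

The modules form a finite abelian category $\Mod(V)$, that is, one equivalent to the finite-dimensional modules over a finite-dimensional algebra \cite{H2}. It is braided monoidal with unit $V$, twist $e^{2\pi iL(0)}$ and a right exact tensor product $\bt$ \cite{H2,HLZ}. The contragredient $X\mapsto X'$ is an anti-equivalence. Because $V\cong V'$, the symmetries of intertwining operators give natural isomorphisms
\begin{equation}\label{eqdual}
\Hom(Y\bt X,V)\cong\Hom(Y,X'),
\end{equation}
see \cite[Section 3]{Mc2}. The number $c$ and all weights $h$ are rational \cite{Mi1}, so the integer $N$ of the Introduction exists.

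Let $\cZ=\cZ(V)$ be the algebra of natural endomorphisms of the identity functor of $\Mod(V)$. It is commutative and finite-dimensional. It contains
\[
\nu:=2\pi i\cdot(\text{nilpotent part of }L(0)),
\]
and $\nu^r=0$.

\subsection{Traces and pseudo-traces}\label{SStraces}
The following description of pseudo-trace functions is convenient for us; compare \cite{AN,GR,GZ,St}. A \emph{trace} is a family of linear maps $\xi_P:\End(P)\to\CC$, indexed by the projective modules, such that $\xi_P(fg)=\xi_Q(gf)$ for all $g:P\to Q$ and $f:Q\to P$. Traces form a finite-dimensional space $\cB=\cB(V)$, on which $\cZ$ acts by $(z\xi)_P(f)=\xi_P(z_Pf)$.

The exact functor $M\mapsto M_h$ is represented by a projective module $P_h$. A zero mode $o(v)$ is a natural endomorphism of this functor, so it defines an element of $\End(P_h)$. We put
\begin{equation}\label{eqpseudo}
\xi(v,\tau):=\sum_h\xi_{P_h}\big(o(v)e^{\tau\nu}\big)\,q^{h-c/24}.
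\end{equation}
These are the pseudo-trace functions of $V$, and the action of $z\in\cZ$ inserts $z$ into a pseudo-trace. A module $M$ gives the trace
\[
(\chi_M)_P(f):=\Tr\big(f\text{ acting on }\Hom(P,M)\big),
\]
for which $\chi_M(v,\tau)=Z_M(v,\tau)$ and $\nu\chi_M=0$. Evaluating on the identities of indecomposable projectives shows that the $\chi_X$ with $X$ simple are linearly independent.

If $p$ is a prime not dividing $N$, then $h-c/24$ has a well-defined residue modulo $p$. For $s\in\ZZ/p\ZZ$ we let $\xi^{[s]}(v,\tau)$ be the part of the sum (\ref{eqpseudo}) in which $h-c/24\equiv s\pmod p$.

\begin{lem}\label{lemsep}
Fix $s$. If $\xi^{[s]}(v,\tau)=0$ for all $v$ and $\tau$, then $\xi=0$. In particular a trace is determined by the function (\ref{eqpseudo}).
\end{lem}
\begin{proof}
The vector $w\in(P_h)_h$ corresponding to the identity of $P_h$ generates $P_h$. The submodule generated by one vector is spanned by its images under single modes \cite[Proposition 4.5.6]{LL}. Hence $(P_h)_h=\{o(v)w\}$, and every endomorphism of $P_h$ comes from a zero mode. The hypothesis therefore gives $\xi_{P_h}=0$ whenever $h-c/24\equiv s$.

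The projective cover of a simple module $X$ is a summand of $P_h$ as soon as $X_h\neq0$. So it is enough to show that $X_h\neq0$ for all large $h$ in the coset of $\ZZ$ containing the weights of $X$. This is clear if $L(-1)$ is injective on $X$. Otherwise $X$ has a vacuum-like vector, so that $X\cong V$ \cite[Section 4.7]{LL}. In that case $V_2$ contains the nonzero Virasoro vector and $L(-1)$ is injective in positive weights.
\end{proof}

\section{Rigidity}\label{Srigid}
By Subsection \ref{SSVOA}, Theorem \ref{thmrigid} is a special case of the next result. We suppress associativity and unit isomorphisms.

\begin{thm}\label{thmcat}
Let $\cC$ be a finite $\CC$-linear abelian category with a braided monoidal structure, such that $\bt$ is bilinear and right exact and the unit $\one$ is simple. Suppose there are an anti-equivalence $X\mapsto X'$ and natural isomorphisms $\Hom(Y\bt X,\one)\cong\Hom(Y,X')$. Then every object of $\cC$ is rigid.
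\end{thm}

Let $\beta$ be the braiding and fix an object $X$. Let $\ev:X'\bt X\to\one$ correspond to the identity of $X'$, and put $\varepsilon:=\ev\circ\beta_{X,X'}:X\bt X'\to\one$. The pairing $\ev$ is \emph{perfect}, by which we mean that for all $Y$ the maps
\begin{align*}
\Hom(Y,X')&\to\Hom(Y\bt X,\one),& f&\mapsto\ev(f\bt1),\\
\Hom(Y,X)&\to\Hom(X'\bt Y,\one),& f&\mapsto\ev(1\bt f)
\end{align*}
are bijective. By naturality of the braiding, $\varepsilon$ is perfect too.

The first paragraph of the following proof is the rigidity criterion of \cite[Section 3]{Mc2}.

\begin{lem}\label{lemcurl}
If $X$ is not rigid, there is a morphism $\iota:K\to X\bt X'$ such that $\varepsilon\iota$ is an epimorphism and, for both choices of sign,
\begin{equation}\label{eqcurl}
(\varepsilon\bt1_{X'})\circ\big(1_X\bt\beta_{X',X'}^{\pm1}\big)\circ(\iota\bt1_{X'})=0.
\end{equation}
\end{lem}
\begin{proof}
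Put $Q=X\bt X'$ and $E=Q'$. Then
\[
\Hom(Y,E)\cong\Hom(Y\bt X\bt X',\one)\cong\Hom(Y\bt X,X),
\]
so $E$ is the internal endomorphism algebra of $X$. Its unit $u:\one\to E$ corresponds to $\varepsilon$ and to $1_X$ under these bijections. Let $\Phi:Q\to E$ correspond to $1_X\bt\ev:Q\bt X\to X$. The left action of $E$ on $X$ is adjoint under $\ev$ to a right action on $X'$, and $\Phi$ is right $E$-linear for this action. So the image of $\Phi$ is a right ideal. Suppose that $u$ factors through this image. Then $\Phi$ is an epimorphism, and hence an isomorphism because $Q$ and $Q'$ have the same length. The morphism $\mathrm{coev}:=\Phi^{-1}u$ satisfies $(1\bt\ev)(\mathrm{coev}\bt1)=1_X$ by construction. The second zigzag identity follows from the first because $\ev$ is perfect. So $X$ would be rigid.

Therefore $u$ has nonzero image in the cokernel of $\Phi$. Write the cokernel map as $\iota':Q'\to K'$ for some $\iota:K\to Q$. The condition $\iota'u\neq0$ says that $\varepsilon\iota\neq0$, and this makes $\varepsilon\iota$ an epimorphism because $\one$ is simple. The condition $\iota'\Phi=0$ says that $\varepsilon\circ(1_X\bt w)=0$, where
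\[
w:=(\ev\bt1_{X'})\circ(1_{X'}\bt\iota):X'\bt K\to X'.
\]
Since $\varepsilon$ is perfect, $w=0$.

By the hexagon axiom, the left side of (\ref{eqcurl}) with the plus sign is
\[
(\ev\bt1)\circ\beta_{Q,X'}\circ(\iota\bt1)=w\circ\beta_{K,X'}=0.
\]
For the minus sign, write $\varepsilon\circ\beta_{X',X}=\ev\circ(\alpha\bt1)$ with $\alpha\in\End(X')$, as we may since $\ev$ is perfect. The left side of (\ref{eqcurl}) is then
\[
(\varepsilon\beta_{X',X}\bt1)\circ\beta_{X',Q}^{-1}\circ(\iota\bt1)=w\circ(\alpha\bt1_K)\circ\beta_{X',K}^{-1}=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcat}]
Suppose $X$ is not rigid and take $\iota$ as in Lemma \ref{lemcurl}. Put $Y_n=X^{\bt n}\bt X'^{\bt n}$. Let the generators $s_1,\dots,s_{n-1}$ of the braid group act on the last $n$ factors, and set $b_j=s_1s_2\cdots s_{j-1}$ for $1\leq j\leq n$. Letting $\varepsilon$ and $\iota$ act on the two middle factors, define
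\begin{align*}
\pi_j&:=(1\bt\varepsilon\bt1)\circ b_j:Y_n\to Y_{n-1},\\
\iota_j&:=b_j^{-1}\circ(1\bt\iota\bt1):X^{\bt(n-1)}\bt K\bt X'^{\bt(n-1)}\to Y_n.
\end{align*}
Then $\pi_j\iota_j=1\bt\varepsilon\iota\bt1$, which is an epimorphism by right exactness.

We claim that $\pi_j\iota_k=0$ for $j\neq k$. The braid relations give $b_js_l=s_{l+1}b_j$ for $l\leq j-2$. So for $j>k$,
\[
b_jb_k^{-1}=(s_k^{-1}\cdots s_2^{-1})\,s_1\,(s_2\cdots s_{j-1}).
\]
Taking inverses deals with $j<k$. In either case $b_jb_k^{-1}=xs_1^{\pm1}y$ with $x,y$ words in $s_2^{\pm1},\dots,s_{n-1}^{\pm1}$. These words act only on the last $n-1$ factors, so $x$ can be moved past $\varepsilon$ and $y$ past $\iota$. What remains between them is the morphism (\ref{eqcurl}) tensored with identities. This proves the claim.

It follows that the map
\[
\Hom(Y_{n-1},\one)^{\oplus n}\to\Hom(Y_n,\one),\qquad(f_j)\mapsto\sum_jf_j\pi_j
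\]
is injective. Hence $\dim\Hom(Y_n,\one)\geq n!$, and $Y_n$ has length at least $n!$.

On the other hand, let $C$ bound the length of a tensor product of two simple objects. Right exactness gives $\mathrm{length}(Y\bt Y^*)\leq C\cdot\mathrm{length}(Y)\,\mathrm{length}(Y^*)$ for any two objects $Y$ and $Y^*$. So the length of $Y_n$ grows at most exponentially, a contradiction.
\end{proof}

\section{Standard modular invariance}\label{Sstandard}
We quote two theorems. The first is Miyamoto's extension of Zhu's theorem \cite{Mi1}, in the form given to it by \cite{AN,GR,GZ}. By Lemma \ref{lemsep} we may identify a trace with its function.

\begin{thm}\label{thmMiy}
The series (\ref{eqpseudo}) converge for $\tau\in\HH$, and $\Gamma$ acts on $\cB$ from the right by
\[
(\xi|\gamma)(v,\tau)=(m\tau+d)^{-k}\xi(v,\gamma\tau)\qquad(v\in V_{[k]}).\tag*{$\Box$}
\]
\end{thm}

From (\ref{eqpseudo}) we have
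\begin{equation}\label{eqTN}
\xi|T^N=e^{N\nu}\xi.
\end{equation}
So if $T_1\in\Gamma$ is conjugate to $T^{\pm1}$, then $\xi|T_1^{Nn}$ is a polynomial function of $n\in\ZZ$.

\medskip
By Theorem \ref{thmrigid}, $\Mod(V)$ is a ribbon category. For modules $W$ and $X$, the \emph{open Hopf link} $h_{W,X}\in\End(X)$ is the partial trace over $W$ of the double braiding of $W$ with $X$. It is natural in $X$, so it defines $h_W\in\cZ$. The map $W\mapsto h_W$ is additive on exact sequences and satisfies $h_{W_1\bt W_2}=h_{W_1}h_{W_2}$.

The second theorem is the formula on which McRae bases the proof of \cite[Main Theorem 1]{Mc2}; see \cite[Section 1.3]{Mc2}. He proves it for rigid module categories, allowing pseudo-traces in $\chi_V|S$. Theorem \ref{thmrigid} removes the rigidity hypothesis.

\begin{thm}\label{thmMc}
For every strongly finite $V$ and every $V$-module $W$,
\[
\chi_W|S=h_W\cdot(\chi_V|S).\tag*{$\Box$}
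\]
\end{thm}

Conventions that exchange $S$ with $S^{-1}$, or reverse the braiding, only replace $h_W$ by $h_{W'}$. This has no effect on what follows.

We set
\[
t:=\chi_V|S,\qquad\cR:=\cZ t\subseteq\cB.
\]
The rule $(zt)(z't)=zz't$ makes $\cR$ a finite-dimensional commutative algebra with identity $t$. For $x\in\CC$, the operator $e^{x\nu}$ acts on $\cR$ as multiplication by a unit.

\section{$\ZZ_p$-twisted trace functions}\label{Stwisted}
In this section $p$ is a prime with $p\equiv1\pmod N$, and $\zeta=e^{2\pi i/p}$. Let $\Sigma_p$ be the set of $\gamma=\mat abpd\in\Gamma$ with $\gamma\equiv S\pmod N$. Thus $N$ divides $a$ and $d$, while $p$ does not divide $a$. For $\gamma\in\Sigma_p$ and a $V$-module $M$ we define
\begin{equation}\label{eqLambda}
\Lambda_M(\gamma):=e^{-d\nu/p}(\chi_M|\gamma)\in\cB.
\end{equation}
These vectors are logarithmic counterparts of Bantay's $\Lambda$-matrices \cite{Ba}. Our aim is the following identity.

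\begin{prop}\label{propkey}
For $\gamma\in\Sigma_p$ we have $\Lambda_M(\gamma)\in\cR$. There are integers $n_{X,s}$, depending on $M$ and $p$ but not on $\gamma$, such that in the algebra $\cR$
\begin{equation}\label{eqkey}
\Lambda_M(\gamma)\,\Lambda_V(\gamma)^{p-1}=\sum_X\Big(\sum_{s\bmod p}n_{X,s}\zeta^{sa}\Big)\,\chi_X|S.
\end{equation}
Here $X$ runs over the simple $V$-modules.
\end{prop}

\subsection{The cyclic permutation orbifold}
Let $g$ be the cyclic shift of $A:=V^{\otimes p}$, and let $A^j$ be its $\zeta^j$-eigenspace. The fixed point subVOA $U:=A^0$ has central charge $pc$. It is simple \cite{DM}, self-dual and of CFT type, and it is $C_2$-cofinite by \cite{Mi2}. So $U$ is strongly finite, and Sections \ref{S2} to \ref{Sstandard} apply to it.

We use the following description of $\Mod(U)$ from \cite{Mc1}. The $U$-module $J:=A^1$ is invertible of dimension $1$, and $J^{\bt j}\cong A^j$. For a $U$-module $W$, the induced module
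\[
\Ind W:=A\bt W=\bigoplus_{j\bmod p}J^{\bt j}\bt W
\]
is a direct sum of twisted $A$-modules, and $g$ acts compatibly on it, by $\zeta^j$ on the $j$th summand. Induction is a tensor equivalence from $\Mod(U)$ to the category of such sums equipped with a compatible action of $\langle g\rangle$. Its inverse takes $g$-invariants.

Say that a twisted $A$-module lies in \emph{sector} $\kappa\in\ZZ/p\ZZ$ if the modes of $A^j$ change weights by elements of $j\kappa/p+\ZZ$. Sector $0$ consists of the untwisted modules. Let $\cD_\kappa$ consist of the $W$ for which $\Ind W$ lies in sector $\kappa$. Then
\[
\Mod(U)=\bigoplus_\kappa\cD_\kappa,\qquad\cD_\kappa\bt\cD_{\kappa'}\subseteq\cD_{\kappa+\kappa'},\qquad\cB(U)=\bigoplus_\kappa\cB(U)_\kappa.
\]
Comparing the twists of $W$ and $J\bt W$ shows that the double braiding of $J$ with $W\in\cD_\kappa$ is the scalar $\zeta^\kappa$. Hence $h_J$ acts on $\cB(U)_\kappa$ as $\zeta^{\pm\kappa}$, with a sign that does not depend on $\kappa$.

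For $u\in V_{[k]}$ we put
\[
\tilde u:=u\otimes\one\otimes\cdots\otimes\one+\cdots+\one\otimes\cdots\otimes\one\otimes u\in U_{[k]}.
\]

\begin{lem}\label{lemsector}
Let $\kappa\neq0$. Then $\cD_\kappa$ is equivalent to a direct sum of copies of $\Mod(V)$ indexed by $s\in\ZZ/p\ZZ$. Accordingly an element of $\cB(U)_\kappa$ is a tuple $\Xi=(\xi_s)$ with $\xi_s\in\cB$, and each element of $\cZ(U)$ acts on such tuples componentwise through a tuple of elements of $\cZ$. Moreover
\begin{equation}\label{eqeval}
\Xi(\tilde u,\tau)=p^{1-k}\sum_{s\bmod p}\xi_s^{[s]}(u,\tau/p)\qquad(u\in V_{[k]}),
\end{equation}
and these values determine $\Xi$.
\end{lem}
\begin{proof}
Barron, Dong and Mason \cite{BDM} construct an equivalence $M\mapsto\cT_\kappa(M)$ from $V$-modules to twisted $A$-modules in sector $\kappa$. The module $\cT_\kappa(M)$ has the same underlying space as $M$. On it, a state $u$ in the first tensor factor acts by $Y_M(\Delta_p(z)u,z^{1/p})$, and the other factors use the other branches of $z^{1/p}$. Here $\Delta_p(z)$ is the change of coordinates for $z\mapsto z^{1/p}$. On the cylinder that map is a dilation by $1/p$, so that $\Delta_p(1)=p^{-L[0]}$. As operators on $M$ we therefore have
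\begin{equation}\label{eqBDM}
L^A(0)-\frac{pc}{24}=\frac1p\Big(L(0)-\frac c{24}\Big),\qquad o(\tilde u)=p^{1-k}o(u).
\end{equation}

Let $\cT_\kappa(M)^s$ be the sum of the $M_h$ with $h-c/24\equiv s\pmod p$. The modes of $A^j$ map $\cT_\kappa(M)^s$ into $\cT_\kappa(M)^{s+j\kappa}$. So the operator $\varphi$ acting on $\cT_\kappa(M)^s$ by $\zeta^{s/\kappa}$ (division modulo $p$) is a compatible action of $g$, and it is natural in $M$. Any compatible action is $\varphi$ times an automorphism of $M$ of order dividing $p$, and $M$ splits into the eigenspaces of that automorphism. Taking $g$-invariants, we find that
\[
(M_s)_s\mapsto\bigoplus_s\cT_\kappa(M_s)^s
\]
is an equivalence $\Mod(V)^{\oplus p}\to\cD_\kappa$.

Formula (\ref{eqeval}) now follows from (\ref{eqpseudo}) and (\ref{eqBDM}). Its $p$ summands involve disjoint sets of powers of $q$. So the left side determines every $\xi_s^{[s]}$, and hence every $\xi_s$ by Lemma \ref{lemsep}.
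\end{proof}

\subsection{$S$-transforms of twisted traces}
Fix $\gamma=\mat abpd\in\Sigma_p$. For a $U$-module $W$ we consider
\[
\chi_W^a:=\sum_{j\bmod p}\zeta^{ja}\chi_{J^{\bt j}\bt W}\in\cB(U),
\]
which is the trace over $\Ind W$ with $g^a$ inserted. Theorem \ref{thmMc} for $U$ gives
\[
\chi^a_W|S=h_W\Big(\sum_j\zeta^{ja}h_J^j\Big)(\chi_U|S).
\]
The sum in parentheses is $p$ times the projection onto the sector $\kappa$ where $h_J=\zeta^{-a}$, and $\kappa\neq0$. Therefore
\begin{equation}\label{eqtwMc}
\chi_W^a|S\in\cB(U)_\kappa\quad\text{and}\quad\chi_W^a|S=h_W\cdot(\chi_U^a|S).
\end{equation}
By Lemma \ref{lemsector} we may regard $\chi_W^a|S$ as a tuple of elements of $\cB$. We compute it in two cases.

\begin{lem}\label{lemuntw}
For $W\in\cD_0$ there are integers $n_{X,s}$, not depending on $a$, such that every component of $\chi_W^a|S$ equals
\[
\sum_X\Big(\sum_{s\bmod p}n_{X,s}\zeta^{sa}\Big)\chi_X|S.
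\]
For $W=U$ every component equals $t$.
\end{lem}
\begin{proof}
Here $\Ind W$ is an untwisted $A$-module with a compatible action of $g$. Take a composition series for this joint structure. The simple $A$-modules are the tensor products of $p$ simple $V$-modules. So a composition factor is of one of two kinds. It may be a sum of $p$ such products permuted cyclically by $g$, and then it contributes nothing to a trace containing $g^a$. Or it is $X^{\otimes p}$ with $X$ simple, where $g$ acts as $\zeta^s$ times the cyclic shift. Let $n_{X,s}$ count the factors of the second kind.

Since $g^a$ is a $p$-cycle, such a factor contributes $\zeta^{sa}p\,\chi_X(u,p\tau)$ to $\chi_W^a(\tilde u,\tau)$. The $S$-transform of $p\,\chi_X(u,p\tau)$ is
\[
\tau^{-k}p\,\chi_X(u,-p/\tau)=p^{1-k}(\chi_X|S)(u,\tau/p).
\]
Now compare with (\ref{eqeval}). For $W=U$ we have $\Ind U=V^{\otimes p}$ with $g$ acting by the shift.
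\end{proof}

\begin{lem}\label{lemtw}
Let $M$ be a $V$-module and put $W_M:=\cT_1(M)^0\in\cD_1$. The component of $\chi_{W_M}^a|S$ with index $0$ is $\Lambda_M(\gamma)$.
\end{lem}
\begin{proof}
If $N$ divides $n$, then $n(h-c/24)$ is an integer for all weights $h$. So for $\xi\in\cB$,
\begin{equation}\label{eqshift}
\xi\Big(u,\frac{\tau+n}p\Big)=\sum_{s\bmod p}\zeta^{sn}\big(e^{n\nu/p}\xi\big)^{[s]}(u,\tau/p).
\end{equation}
We have $J^{\bt j}\bt W_M\cong\cT_1(M)^j$ and $\nu\chi_M=0$. Thus (\ref{eqBDM}), together with (\ref{eqshift}) for $n=a$, gives
\[
\chi_{W_M}^a(\tilde u,\tau)=p^{1-k}\sum_j\zeta^{ja}\chi_M^{[j]}(u,\tau/p)=p^{1-k}\chi_M\Big(u,\frac{\tau+a}p\Big).
\]
Put $\tau'=(\tau-d)/p$. As $ad-bp=1$, we have $\gamma\tau'=(a-1/\tau)/p$ and $p\tau'+d=\tau$. Using (\ref{eqshift}) for $n=-d$, we obtain
\[
(\chi_{W_M}^a|S)(\tilde u,\tau)=p^{1-k}(\chi_M|\gamma)(u,\tau')=p^{1-k}\sum_s\zeta^{-sd}\Lambda_M(\gamma)^{[s]}(u,\tau/p).
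\]
By Lemma \ref{lemsector} the component with index $s$ is $\zeta^{-sd}\Lambda_M(\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
For a $U$-module $W$, let $z_W\in\cZ$ be the element through which $h_W$ acts on the component with index $0$ of $\cB(U)_\kappa$. Then $z_{W_1\bt W_2}=z_{W_1}z_{W_2}$. By (\ref{eqtwMc}) and the last sentence of Lemma \ref{lemuntw}, the component with index $0$ of $\chi_W^a|S$ is $z_Wt$. Lemma \ref{lemtw} then gives $\Lambda_M(\gamma)=z_{W_M}t\in\cR$.

The module $W=W_M\bt W_V^{\bt(p-1)}$ lies in $\cD_0$ and does not depend on $\gamma$. It satisfies $z_Wt=\Lambda_M(\gamma)\Lambda_V(\gamma)^{p-1}$. Applying Lemma \ref{lemuntw} to $W$ gives (\ref{eqkey}).
\end{proof}

\section{Calculation of the modular transforms}\label{Scalc}

\subsection{Matrices with prime lower left entry}
Fix a $V$-module $M$. For $x\in\ZZ$ put
\[
\gamma_x:=\begin{pmatrix}x-1&x-2\\x&x-1\end{pmatrix}=S\,T_1^{\,x-1},\qquad T_1:=\begin{pmatrix}2&1\\-1&0\end{pmatrix}=(ST)^{-1}T(ST).
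\]
By the remark after (\ref{eqTN}), there is a polynomial $G_M:\CC\to\cB$ with
\[
G_M(x)=\chi_M|\gamma_x\qquad\text{for all }x\equiv1\pmod N.
\]
Note that $\gamma_p\in\Sigma_p$ and that $G_V(1)=t$.

\begin{prop}\label{propprime}
For all sufficiently large primes $p\equiv1\pmod N$ and all $\gamma=\mat abpd\in\Sigma_p$,
\begin{equation}\label{eqprime}
\chi_M|\gamma=\Psi(p,d),\qquad\text{where}\quad\Psi(x,y):=e^{(y+1-x)\nu/x}\,G_M(x).
\end{equation}
\end{prop}
\begin{proof}
Choose a basis of $\cB$ that contains a basis of $\cR$. Let $\mathbf K\subset\CC$ be the field generated over $\QQ$ by the following finitely many numbers: the matrix entries of $S$, $T$ and $\nu$; the coordinates of the $\chi_X$ with $X$ simple; the structure constants of $\cR$; and the values on the basis of the algebra homomorphisms $\cR\to\CC$. This field does not depend on $p$. Being finitely generated, it meets $\overline\QQ$ in a number field. If $p$ is large, then $p$ is unramified in that number field, and so
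\begin{equation}\label{eqK}
\mathbf K\cap\QQ(\zeta)=\QQ.
\end{equation}

By (\ref{eqLambda}), the left side of (\ref{eqkey}) has coordinates in $\mathbf K$. The vectors $\chi_X|S$ are linearly independent and have coordinates in $\mathbf K$. Hence each coefficient $\sum_sn_{X,s}\zeta^{sa}$ lies in $\mathbf K$, and is rational by (\ref{eqK}). Changing $a$ replaces this coefficient by a Galois conjugate, so it does not depend on $a$. Applying this to $M$ and to $V$, we get for all $\gamma\in\Sigma_p$
\begin{equation}\label{eqindep}
\Lambda_M(\gamma)\Lambda_V(\gamma)^{p-1}=\Lambda_M(\gamma_p)\Lambda_V(\gamma_p)^{p-1},\qquad\Lambda_V(\gamma)^p=\Lambda_V(\gamma_p)^p.
\end{equation}

Next we show that $\Lambda_V(\gamma_p)$ is a unit. We have $G_V(p)=e^{(p-1)\nu/p}\Lambda_V(\gamma_p)\in\cR$ for infinitely many $p$, so the polynomial $G_V$ takes all its values in $\cR$. The determinant of multiplication by $G_V(x)$ on $\cR$ is a polynomial in $x$ which equals $1$ at $x=1$. So $G_V(p)$, and with it $\Lambda_V(\gamma_p)$, is a unit for all large $p$.

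By (\ref{eqindep}), the element $w:=\Lambda_V(\gamma)\Lambda_V(\gamma_p)^{-1}$ satisfies $w^p=t$. It has coordinates in $\mathbf K$. So every homomorphism $\cR\to\CC$ sends $w$ to a $p$th root of unity in $\mathbf K$, which is $1$ by (\ref{eqK}). Thus $w$ is unipotent and of finite order, whence $w=t$.

We may now cancel $\Lambda_V(\gamma)=\Lambda_V(\gamma_p)$ in the first equation of (\ref{eqindep}). This gives $\Lambda_M(\gamma)=\Lambda_M(\gamma_p)$, which is (\ref{eqprime}).
\end{proof}

\subsection{The principal congruence subgroup}
The next theorem is the heart of the matter.

\begin{thm}\label{thmpoly}
For every $V$-module $M$ there is a polynomial map $F:\CC^2\to\cB$ such that
\[
\chi_M|\sigma=F(m,d)\qquad\text{for all }\sigma=\mat abmd\in\Gamma(N).
\]
It satisfies $F((x,y)\sigma)=F(x,y)|\sigma$ for all $\sigma\in\Gamma(N)$.
\end{thm}
\begin{proof}
Since $\nu$ is nilpotent, $\Psi$ is a rational map which is regular where $x\neq0$. We first show that
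\begin{equation}\label{eqcoset}
\chi_M|\gamma=\Psi(m,d)\qquad\text{for all }\gamma=\mat abmd\equiv S\pmod N.
\end{equation}
Here $m\neq0$, because $m\equiv1\pmod N$ and $N\geq2$.

Suppose that $d\neq0$. The matrix $\gamma L^{Nn}$ is congruent to $S$ and has bottom row $(m+Nnd,d)$. As $\gcd(m,Nd)=1$, Dirichlet's theorem shows that $m+Nnd$ is a large positive prime for infinitely many $n\in\ZZ$. For these $n$, Proposition \ref{propprime} gives
\[
\chi_M|\gamma L^{Nn}=\Psi(m+Nnd,d).
\]
The left side is a polynomial in $n$, and the right side is a rational function of $n$ that is regular at $0$. So they agree at $n=0$.

If $d=0$, apply this to $\gamma T^N$, whose bottom row is $(m,Nm)$. Then use (\ref{eqTN}) and the identity $\Psi(m,Nm)=e^{N\nu}\Psi(m,0)$. This proves (\ref{eqcoset}).

For $\sigma\in\Gamma(N)$ with bottom row $(m,d)$, the matrix $\sigma S$ has bottom row $(d,-m)$. Hence $\chi_M|\sigma=F(m,d)$ with
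\[
F(x,y):=\Psi(y,-x)|S^{-1}.
\]
This is a rational map, regular where $y\neq0$. For each $\sigma\in\Gamma(N)$, the identity $F((x,y)\sigma)=F(x,y)|\sigma$ holds whenever $(x,y)$ is the bottom row of an element of $\Gamma(N)$. Such points are Zariski dense in $\CC^2$, so it holds as an identity of rational maps. The polar divisor of $F$ is therefore stable under $\Gamma(N)$. It is supported on the line $y=0$, which is moved by $T^N$. So $F$ has no poles and is a polynomial.
\end{proof}

Write $F=\sum_jF_j$ with $F_j$ homogeneous of degree $j$. Each $F_j$ has the same equivariance property as $F$, and $\chi_M=\sum_jF_j(0,1)$.

\begin{proof}[Proof of Theorem \ref{thmrep}]
The polynomial $F_j$ amounts to a $\Gamma(N)$-equivariant linear map from $\Sym^j(\CC^2)$ to $\cB$. The group $\Gamma(N)$ is Zariski dense in $\SL_2$, so the $\Sym^j(\CC^2)$ are irreducible and pairwise inequivalent as its representations. Hence this map is zero or injective. Now $T^N$ has a Jordan block of size $j+1$ on $\Sym^j(\CC^2)$, whereas $(e^{N\nu}-1)^r=0$ on $\cB$. It follows that
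\begin{equation}\label{eqdeg}
F_j=0\qquad\text{for }j\geq r.
\end{equation}

So the $\Gamma(N)$-span of $\chi_M$ is a sum of copies of the $\Sym^j(\CC^2)$ with $j<r$. The same holds for its translates by $\Gamma$, because $\Gamma(N)$ is normal and $\Sym^j(\CC^2)$ is a representation of all of $\Gamma$. Therefore it holds for $\cW$. We conclude that $\cW\cong\bigoplus_{j<r}\Sym^j(\CC^2)\otimes\rho_j$, where
\[
\rho_j=\Hom_{\Gamma(N)}(\Sym^j(\CC^2),\cW)
\]
is a representation of $\Gamma/\Gamma(N)$.
\end{proof}

\subsection{Quasimodularity}
It remains to pass from polynomials to quasimodular forms, which is a classical device.

\begin{proof}[Proof of Theorem \ref{thmmain}]
For each $\tau$, the linear forms
\[
\ell_1(x,y;\tau):=x\tau+y,\qquad\ell_2(x,y;\tau):=E_2(\tau)(x\tau+y)-\frac x{2\pi i}
\]
in $(x,y)$ are linearly independent. A direct calculation with (\ref{eqE2}) shows that for $\gamma\in\Gamma$,
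\begin{equation}\label{eqell}
\begin{aligned}
\ell_1((x,y)\gamma;\tau)&=(m\tau+d)\,\ell_1(x,y;\gamma\tau),\\
\ell_2((x,y)\gamma;\tau)&=(m\tau+d)^{-1}\ell_2(x,y;\gamma\tau).
\end{aligned}
\end{equation}
Fix $v\in V_{[k]}$ and define holomorphic functions $f_{j,i}$ on $\HH$ by
\begin{equation}\label{eqfji}
F_j(x,y)(v,\tau)=\sum_{i=0}^jf_{j,i}(\tau)\,\ell_1(x,y;\tau)^{j-i}\,\ell_2(x,y;\tau)^i.
\end{equation}
Setting $(x,y)=(0,1)$, summing over $j$ and using (\ref{eqdeg}) gives the expansion of $Z_M(v,\tau)$ stated in the theorem.

Let $\gamma\in\Gamma$. By (\ref{eqell}), the function
\[
(m\tau+d)^{-(k+j-2i)}f_{j,i}(\gamma\tau)
\]
is the coefficient obtained in (\ref{eqfji}) when $F_j$ is replaced by the $\cB$-valued polynomial $(x,y)\mapsto F_j((x,y)\gamma^{-1})|\gamma$. If $\gamma\in\Gamma(N)$, this polynomial is $F_j$ itself. So $f_{j,i}$ transforms with weight $k+j-2i$ under $\Gamma(N)$.

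For general $\gamma$, the displayed function has period $N$. It is a linear combination of functions (\ref{eqpseudo}) with coefficients that are polynomials in $\tau$ and $E_2(\tau)$. Hence it is $O(|\tau|^C|q|^{h_0-c/24})$ for some $C$ as $\mathrm{Im}\,\tau\to\infty$ in a vertical strip. Its expansion in powers of $q^{1/N}$ therefore has no exponent smaller than $h_0-c/24$.
\end{proof}

For the question of Mason and Mertens this has the following consequence: among strongly finite VOAs, the congruence condition is never an extra requirement.

\begin{cor}
Let $V$ be strongly finite, let $M$ be a $V$-module and let $v\in V_{[k]}$. If $Z_M(v,\tau)$ is modular of weight $k$ on some subgroup of finite index in $\SL_2(\ZZ)$, then it is modular on $\Gamma(N)$.
\end{cor}
\begin{proof}
The equality $F(x,y)(v,\tau)=Z_M(v,\tau)$ holds at the bottom rows of a subgroup of finite index in $\Gamma(N)$. These are Zariski dense, so it holds for all $(x,y)$. Now apply Theorem \ref{thmpoly}.
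\end{proof}

\begin{rmk}
Theorem \ref{thmrep} describes the subrepresentation $\cW\subseteq\cB$ generated by the ordinary traces. We make no claim about pseudo-trace functions outside $\cW$.
\end{rmk}

\end{document}
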